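# From the von Neumann–Richtmyer viscosity to BV solutions of the full Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1950, von Neumann and Richtmyer proposed to compute shocks by adding to the pressure of a gas a term quadratic in the velocity gradient. We show that their equations, for an ideal gas in one dimension, have global solutions for large smooth data with nonnegative total pressure. We then prove that, as the viscous length tends to zero, these solutions converge to the entropy solution of the full Euler system whenever the limiting data have small total variation. No uniform pointwise bound on the viscous solutions is assumed. The limit is Hölder stable under perturbations of the data that are small only in energy.

## 1. Introduction

In mass coordinates, a one-dimensional ideal gas obeys

$$v_t-u_x=0,\qquad u_t+p_x=0,\qquad (e+\tfrac12u^2)_t+(pu)_x=0. \tag{1.1}$$

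Here $v$ is the specific volume and $u$ the velocity. In terms of the temperature $\theta$, the pressure, internal energy and entropy are

$$p=\frac\theta v,\qquad e=\frac{\theta}{\gamma-1},\qquad S=\frac{\ln\theta}{\gamma-1}+\ln v,\qquad \gamma>1 .$$

For data of small total variation, Glimm [12] constructed global entropy solutions. They form an $L^1$-Lipschitz semigroup [2, 3].

The first shock-capturing method for (1.1) is older than this theory. Von Neumann and Richtmyer [18] replaced (1.1) by

$$v_t-u_x=0,\qquad u_t+P_x=0,\qquad e_t+Pu_x=0,\qquad P=p+q,\quad q=-\frac{\varepsilon^2|u_x|u_x}{v}. \tag{1.2}$$

They showed that the travelling waves of (1.2) obey the Rankine–Hugoniot conditions and have width of order $\varepsilon$, whatever their strength. Quadratic viscosities have been standard in Lagrangian computations ever since.

The question left open is whether solutions of the Cauchy problem for (1.2) converge to those of (1.1) once shocks form and interact. The scalar analogue was studied by Raviart [19] and by Marcati and Natalini [16]. We know of no convergence theorem for the system.

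The available methods do not apply to it. The theorem of Bianchini and Bressan [1] concerns a uniformly parabolic regularization, whereas the linearization of (1.2) at a constant state has no dissipation at all. Compensated compactness requires more entropies than (1.1) has.

Chen, Kang and Vasseur [6] found another route for the barotropic Navier–Stokes equations. Instead of bounding the variation of the viscous solution, they show that it stays close in weighted relative entropy to a front tracking function whose shocks are moved by the viscous solution itself. This approach, which builds on [7, 13], has since been applied to outflow boundaries [17] and to a planar shock in two dimensions [4]. For the full Euler system, related results on single waves appear in [10, 11]. In all these works the dissipation is linear in the gradients.

We use the idea of [6] to answer the question for (1.2):

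*Every small BV entropy solution of the full Euler system is a limit of solutions of the von Neumann–Richtmyer equations.*

*These solutions are stable, within the class of such limits, under perturbations of small energy and arbitrary amplitude.*

## 2. Statement of the results

We write states as $U=(v,u,\theta)$ and fix $U_*$ with $v_*,\theta_*>0$. The relative entropy, multiplied by the reference temperature, is

$$\begin{aligned}\eta(U|\bar U)&=\tfrac12(u-\bar u)^2+e-\bar e+\bar p(v-\bar v)-\bar\theta(S-\bar S)\\&=\tfrac12(u-\bar u)^2+\bar\theta\Big(\phi(v/\bar v)+\frac{\phi(\theta/\bar\theta)}{\gamma-1}\Big),\qquad \phi(z)=z-1-\ln z.\end{aligned}$$

A *solution* of (1.2) is a function $U$ on $[0,\infty)\times\mathbb R$ that satisfies the equations almost everywhere and has the following properties on each strip $[0,T]\times\mathbb R$:

- $U$ is bounded and Lipschitz, $v$ and $\theta$ are bounded away from zero, and $U-U_*\in L^\infty_tL^2_x$;
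- $u_x$ is continuous, $P$ is Lipschitz in $x$, and $P\ge0$.

These bounds may depend on the solution and on $\varepsilon$ in any way.

**Theorem 2.1.** *Let $\varepsilon>0$ and $U_0-U_*\in C_c^\infty(\mathbb R)$, with $v_0,\theta_0>0$ and $P|_{t=0}\ge0$. Then (1.2) has a solution with initial value $U_0$.*

Let $\mathcal S_t$ denote the semigroup of (1.1). We use the following facts from [2, Theorems 8.1 and 2.9]. Its domain contains all functions in $U_*+L^1$ of sufficiently small variation, and it is Lipschitz in $L^1$. For piecewise constant data and short times, it is obtained by juxtaposing Riemann solutions. For every $L^1$-Lipschitz curve $\psi$ in its domain,

$$\|\psi(t_1)-\mathcal S_{t_1-t_0}\psi(t_0)\|_{L^1}\le C\int_{t_0}^{t_1}\liminf_{h\downarrow0}\frac{\|\psi(t+h)-\mathcal S_h\psi(t)\|_{L^1}}h\,dt. \tag{2.1}$$

**Theorem 2.2.** *There are $\delta_0,C>0$, depending only on $\gamma$ and $U_*$, with the following property. Let $U^0-U_*\in L^1(\mathbb R)$ with $\mathrm{TV}(U^0)\le\delta_0$. Let $U^\varepsilon$ be any solutions of (1.2) such that*

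$$F_0:=\limsup_{\varepsilon\to0}\int_{\mathbb R}\eta(U^\varepsilon(0)|U^0)\,dx\le1 .$$

*Then, for every $T>0$,*

$$\limsup_{\varepsilon\to0}\ \sup_{0\le t\le T}\int_{\mathbb R}\eta(U^\varepsilon(t)|\mathcal S_tU^0)\,dx\le C(1+T)\sqrt{F_0}.$$

*In particular, if $F_0=0$, then the volume, velocity, total energy and entropy of $U^\varepsilon$ converge to those of $\mathcal S_tU^0$ in $L^\infty(0,T;L^1_{\rm loc})$.*

Data with $F_0=0$ always exist. Truncate $U^0-U_*$ to $|x|\le1/\varepsilon$ and mollify at scale $\sqrt\varepsilon$. Then $\varepsilon u_x=O(\sqrt\varepsilon)$, so $P>0$ and Theorem 2.1 applies.

**Remark 2.3.** We prove Theorem 2.1 by letting the mesh size $h$ tend to zero in the staggered scheme of [18], with time kept continuous. That scheme therefore converges to $\mathcal S_tU^0$ when $h\to0$ first and then $\varepsilon\to0$. We do not treat a fixed ratio $\varepsilon/h$, nor the later variant in which $q$ is switched off in expansions.

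## 3. Relative entropy with weights and shifts

We recall the framework, which goes back to Dafermos and DiPerna [8, 9]. Solutions of (1.2) satisfy

$$S_t=\frac{\varepsilon^2|u_x|^3}{v\theta}\ge0 .$$

For a constant state $\bar U$,

$$\partial_t\eta(U|\bar U)+\partial_x\Psi(U;\bar U)=-\bar\theta S_t,\qquad \Psi(U;\bar U)=(P-\bar p)(u-\bar u). \tag{3.1}$$

The flux $\Psi(U;U_*)$ belongs to $L^\infty_tL^2_x$, so integration against cutoffs gives

$$\int\eta(U(t)|U_*)\,dx+\theta_*\int_0^t\!\!\int S_t\,dx\,dt=\int\eta(U(0)|U_*)\,dx. \tag{3.2}$$

For $V,W$ near $U_*$ and arbitrary $U$,

$$\eta(U|V)\le C\big(\eta(U|W)+|V-W|^2\big). \tag{3.3}$$

Under the hypotheses of Theorem 2.2, the right side of (3.2) is thus at most some constant $\mathcal E$ for all small $\varepsilon$.

Now let $\psi$ and a weight $a>0$ be piecewise constant, with finitely many Lipschitz fronts, and let $\psi=U_*$ for large $|x|$. By (3.1),

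$$\frac d{dt}\int a\,\eta(U|\psi)\,dx=\sum_{\rm fronts}J-\int a\,\theta_\psi\, S_t\,dx. \tag{3.4}$$

For a front $x=X(t)$ with left and right values $(a_\pm,U_\pm)$, we have set $G_\pm=a_\pm\eta(U|U_\pm)$ and

$$J=\dot X\,(G_--G_+)+a_+\Psi(U;U_+)-a_-\Psi(U;U_-),$$

evaluated at $(t,X(t))$. At a stationary contact discontinuity with $a_-=a_+$, one has $J=0$, as observed in [20]. At a shock, the weights and the path $X$ must be chosen so that $J$ is paid for by the dissipation in (3.4).

## 4. Main idea of the proof

As in [6], we construct from $U^\varepsilon$ a function $\psi$ of small variation. We also take from [6] the use of stationary pseudo-shocks and of shifts that may be arbitrarily fast in one direction. The weight is built from the Glimm potential, as in [7].

The main difficulty is that $P$ is controlled neither by the energy nor by the dissipation. There is no heat conduction to damp hot spots, and no estimate on $v_x$. We therefore lay out the viscous profile in a coordinate $\xi$ that depends on the solution:

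$$\xi_x=\chi(v,\theta),$$

where $\chi=1$ near $(v_*,\theta_*)$ and $\chi$ decays rapidly at extreme states. The profile and the weight are then almost flat wherever the gas is in an extreme state, so the large flux there does not enter the estimate. The price is the term $\chi_t$. It contains no derivative of $v$ or $\theta$ in $x$, and the entropy production controls it.

The profile is used only to estimate $J$ at one front at a time. The function $\psi$ remains piecewise constant, so no interactions between viscous profiles arise.

Finally, following Chen, Faile and Krupa [5], we keep enough dissipation to control the shifts, and identify the limit through (2.1). The outcome is the following estimate.

**Theorem 4.1.** *There is $\tau_0>0$ such that, under the hypotheses of Theorem 2.2, the following holds. For $0<\tau\le\tau_0$, $\alpha>0$, $T>0$ and all sufficiently small $\varepsilon$, there is a piecewise constant function $\psi$, with $|\psi-U_*|\le C\delta_0$, such that*

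$$\int\eta(U^\varepsilon(t)|\psi(t))\,dx+\tau\|\psi(t)-\mathcal S_tU^0\|_{L^1}\le C(F_0+\tau^2T)+\alpha,\qquad 0\le t\le T.$$

Section 5 deduces Theorem 2.2 from this estimate. Section 6 sets up the front tracking, Sections 7 and 8 estimate $J$, and Section 9 proves Theorem 4.1. Theorem 2.1 is proved independently in Section 10.

Unless a dependence is indicated, $C$ and $c_0$ denote positive constants that depend only on $\gamma$ and $U_*$.

## 5. Proof of Theorem 2.2

Apply (3.3) with $W=\psi(t)$ and $V=\mathcal S_tU^0$, and use $|V-W|^2\le C|V-W|$. Since $\alpha$ is arbitrary, Theorem 4.1 gives

$$\limsup_{\varepsilon\to0}\sup_{t\le T}\int\eta(U^\varepsilon(t)|\mathcal S_tU^0)\,dx\le C\Big(\frac{F_0}\tau+\tau T\Big).$$

Take $\tau=\tau_0\sqrt{F_0}$ if $F_0>0$, and let $\tau\to0$ if $F_0=0$. The differences of volume, velocity, total energy and entropy are bounded pointwise by $C(\eta+\sqrt\eta)$, which gives the last assertion. ∎

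## 6. Construction of the approximate solutions

This section concerns only the order and strengths of the fronts. Their positions are chosen in Section 9. We fix a small $\delta>0$ and an integer $N\ge2$.

### 6.1. Fronts and solvers

We use $(p,u,S)$ as coordinates and write $\Delta$ for the jump from left to right. A configuration is a finite ordered list of fronts leading from $U_*$ to $U_*$. Each front has a size $\sigma$ and a generation $g\in\{1,\dots,N\}$, and is of one of three kinds.

- An *acoustic front*, of type 1 or 3, is an exact wave of (1.1), with $\sigma=\Delta u$. It is an admissible shock if $\sigma<0$ and a rarefaction if $\sigma>0$.
- A *contact*, of type 2, has $\Delta p=\Delta u=0$ and $\sigma=\Delta S$.
- A *pseudo-shock*, also of type 2, has $\Delta u=0$, $\sigma=(\Delta p,\Delta S)$ and $g=N$.

Two fronts *approach* if the left one has the larger type, or if they have the same acoustic type and at least one is a shock. An interaction replaces two adjacent approaching fronts, of sizes $\sigma,\sigma'$ and generations $g,g'$, as follows.

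*Accurate solver, if $g+g'<N$.* Solve the Riemann problem between the outer states. An outgoing wave of an incoming type continues that incoming front. If two fronts merge, it continues the one of lower generation. Any other outgoing wave is new and has generation $g+g'$.

*Simplified solver, if $g+g'\ge N$.* Acoustic fronts and contacts keep their sizes, and two fronts of the same acoustic type merge into one of size $\sigma+\sigma'$. Arrange them by increasing type. The total velocity jump is preserved, so the remaining mismatch lies in $(p,S)$ only. It is carried by a pseudo-shock placed between types 1 and 3. This pseudo-shock is the incoming one if there is one, and is new otherwise.

Acoustic fronts and contacts of size zero are dropped. Whenever a rarefaction has size greater than $2\delta$, it is replaced by two rarefactions of half its size and of the same generation.

By Glimm's interaction estimate [2, Lemma 7.2], each outgoing size differs from the sum of the corresponding incoming sizes by $O(|\sigma||\sigma'|)$. For the simplified solver, this holds because the error is a $C^2$ function of $(\sigma,\sigma')$ that vanishes when either argument does.

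The initial list is obtained by solving the Riemann problems of a step function $\psi_0$, equal to $U_*$ for large $|x|$, with

$$\mathrm{TV}(\psi_0)\le\delta_0,\qquad \|\psi_0-U^0\|_{L^1}\le\delta .$$

Its fronts have generation 1.

### 6.2. The weight

Set

$$\hat\sigma=2^g|\sigma|,\qquad \mathcal V=\sum\hat\sigma,\qquad \mathcal Q=\sum_{\rm approaching}\hat\sigma\hat\sigma' .$$

The constants $\ell$ and $K$ are fixed in Section 8. With a large constant $\kappa$, define $a$ between consecutive fronts of the list by

$$\ln a=2\ell K\Big(\kappa\mathcal Q+\sum_{\text{1-shocks to the right}}|\sigma|+\sum_{\text{3-shocks to the left}}|\sigma|\Big). \tag{6.1}$$

Thus $a_+/a_-=e^{-2\ell K|\sigma|}$ at a 1-shock, $a_+/a_-=e^{2\ell K|\sigma|}$ at a 3-shock, and $a_+=a_-$ at every other front.

**Lemma 6.1.** *If $\delta_0$ is small, the following hold along any sequence of interactions.*

1. *$\mathcal V\le C\delta_0$ and $1\le a\le2$.*
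2. *At an interaction, $a$ does not increase on either side of the interacting pair. Its value at any given pseudo-shock never increases.*
3. *The sum of all changes in the sizes of pseudo-shocks, including their creation, is at most $C2^{-N}$.*
4. *The numbers of fronts and of interactions are bounded by some $n=n(\psi_0,\delta,N)$.*

*Proof.* Every error term of size $O(|\sigma||\sigma'|)$ is assigned to a front of generation at most $g+g'$. Hence an interaction changes $\mathcal V$ and $\mathcal Q$ by

$$\Delta\mathcal V\le C\hat\sigma\hat\sigma',\qquad \Delta\mathcal Q\le-\hat\sigma\hat\sigma'+C\mathcal V\hat\sigma\hat\sigma'.$$

Splitting a rarefaction changes neither quantity. The usual induction gives $\mathcal V\le C\delta_0$, $\Delta\mathcal Q\le-\frac12\hat\sigma\hat\sigma'$ and $\sum\hat\sigma\hat\sigma'\le C\delta_0^2$. This proves (1).

The total strength of the shocks of either type increases by at most $C|\sigma||\sigma'|$ at an interaction. For $\kappa$ large this proves the first part of (2). When a shock crosses a pseudo-shock, it drops out of the sums in (6.1) at that pseudo-shock. This proves the second part.

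In a simplified interaction, $|\sigma||\sigma'|\le2^{-N}\hat\sigma\hat\sigma'$, which gives (3).

For (4), consider the sum of $(\sigma-\delta)_+$ over all rarefactions. It falls by $\delta$ at each splitting and rises by at most $C|\sigma||\sigma'|$ at an interaction. So there are at most $C/\delta$ splittings. Two given fronts interact at most once. Apart from splittings, a front of generation $k$ is created only when two fronts of lower generation interact. Induction on $k\le N$ bounds the number of fronts ever created, and hence the number of interactions. ∎

## 7. Estimates at rarefaction fronts

The symmetry $(x,u)\mapsto(-x,-u)$ exchanges types 1 and 3, so Sections 7 and 8 treat type 1 only.

A rarefaction front moves with speed $\lambda=\Delta p/\Delta u$. This speed lies strictly between the characteristic speeds of its two states. Adjacent rarefactions of the same type therefore move apart.

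**Lemma 7.1.** *For a rarefaction front of size $\sigma\le2\delta$, with $a_\pm=1$ and $\dot X=\lambda$,*

$$J\le C\sigma\big(\delta+\delta^{-3/2}\varepsilon S_t\big).$$

*Proof.* Let $u_m$ and $p_m$ be the midpoints of $u_\pm$ and $p_\pm$. Let $v_m$ be the average of $v$ with respect to $dp$ along the isentrope joining $U_-$ to $U_+$. Then

$$G_+-G_-=-\sigma(u-u_m)+\Delta p\,(v-v_m)-\Delta\theta\,(S-S_-). \tag{7.1}$$

The jump of $\Psi$ is $-\sigma(P-p_m)-\Delta p\,(u-u_m)$. The terms in $u$ cancel by the choice of $\lambda$, and

$$J=-\sigma(q+B),\qquad B=p-p_m+\lambda^2(v-v_m)-\nu(S-S_-),\qquad \nu=\lambda\Delta\theta/\sigma .$$

Regard $p=e^{(\gamma-1)S}v^{-\gamma}$ as a function of $(v,S)$. It is strictly convex. Its Taylor remainder $R$ beyond first order at $U_-$ therefore satisfies

$$p+|v-v_-|+|S-S_-|\le C(1+R).$$

Moreover $\lambda^2=-p_v(U_-)+O(\delta)$ and $\nu=p_S(U_-)+O(\delta)$. Consequently,

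$$B\ge R-C\delta(1+R)\ge\delta p-C\delta .$$

This proves the lemma where $q\ge-\delta p$.

Where $q<-\delta p$, we have $\varepsilon^2u_x^2>\delta\theta$, and so $\varepsilon S_t\ge\delta^{3/2}\sqrt\theta/v$. Since $P\ge0$,

$$J/\sigma\le C+\nu S-\lambda^2v\le C+\frac{\nu\ln\theta}{\gamma-1}-c_0v .$$

If the right side is positive, then $\theta\ge c_0$ and $v\le C\ln(2+\theta)$. In that case $J/\sigma\le C\ln(2+\theta)\le C\sqrt\theta/v$, which finishes the proof. ∎

For a 1-rarefaction, $\Delta p$ and $\Delta\theta$ are negative. Since $S_+$ grows only logarithmically in $(v,\theta)$, formula (7.1) also gives

$$G_+-G_-\le C|\sigma|\big(1+\sqrt{\eta(U|U_*)}\big). \tag{7.2}$$

Here $S_+$ means the positive part of $S$. Estimate (7.2) bounds the cost of moving the front to the left.

## 8. Estimates at shock fronts

Set $\omega=\sqrt{(\gamma+1)/2}$ and $\ell=\pi/(2\omega)$. Consider a 1-shock $(U_-,U_+)$ of speed $-c<0$ and strength $s=u_--u_+>0$, with weights $a_-=1$ and $a_+=e^{-2\ell Ks}$.

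**Proposition 8.1.** *There are $K,\delta_1,\tau_0>0$ with the following property whenever $|U_\pm-U_*|\le\delta_1$. Let $B>0$, let $\varepsilon$ be small in terms of $B$, and let $U$ solve (1.2). Suppose that*

$$\int_{x_0}^{x_0+\sqrt\varepsilon}\eta(U(t_0)|U_*)\,dx\le B\sqrt\varepsilon .$$

*Then there is a strictly decreasing $C^1$ path $X$ on $[t_0,T]$, with $X(t_0)=x_0$, such that for $\tau\le\tau_0$ and $t_0\le t_1\le T$,*

$$\int_{t_0}^{t_1}\big(J+\tau s|\dot X+c|\big)\,dt\le a_+\theta_+\int_{t_0}^{t_1}\!\!\int_{X}^{X+3\ell\varepsilon}S_t\,dx\,dt+C\tau^2s(t_1-t_0)+C(1+B)\sqrt\varepsilon .$$

*Moreover, (7.2) holds for this shock.*

We rescale to $\varepsilon=1$ until the last step of the proof. The parameters are chosen in this order: a small radius $r$, then a large $K$, then a small $\delta_1$. Constants $C_r$ may depend on $r$, and constants $C_K$ on $r$ and $K$. The symbol $\iota$ denotes a quantity that these choices make as small as we wish.

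### 8.1. The profile

For $|\xi|\le\ell$, let

$$\bar u=\frac{u_-+u_+}2-\frac s2\sin\omega\xi,\qquad b=-\bar u'=\frac{s\omega}2\cos\omega\xi,$$

$$\bar v=v_-+\frac{\bar u-u_-}c,\qquad \bar P=p_--c(\bar u-u_-),\qquad \bar e=e_--\frac{\bar P+p_-}2(\bar v-v_-).$$

Put $\bar q=\bar P-\bar p$. The product $\bar v\bar q=\bar v\bar P-(\gamma-1)\bar e$ is a quadratic polynomial in $\bar u$ with leading coefficient $-\omega^2$. It vanishes at $u_\pm$ by the Rankine–Hugoniot conditions. Hence

$$\bar q=b^2/\bar v,\qquad c\bar v'=-b,\qquad \bar P'=cb,\qquad c\bar\theta\bar S'=b\bar q. \tag{8.1}$$

This is the travelling wave of [18]. Set $a(\xi)=e^{-Ks(\xi+\ell)}$, and extend the profile and the weight by their end values.

### 8.2. The stretched layer

Call $\{|v-v_*|+|\theta-\theta_*|\le r\}$ the *core*. Fix a smooth function $\chi(v,\theta)\in(0,1]$ that equals 1 on the core and equals $\exp(-\ln^2v-\ln^2\theta)$ outside a compact subset of the open quadrant. Given a path $X$, define

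$$\xi(t,x)=-\ell+\int_{X(t)}^x\chi(v,\theta)\,dx',\qquad I(t)=\{x:|\xi(t,x)|<\ell\}.$$

From now on, barred quantities and $a$ are evaluated at $\xi$, and $\eta=\eta(U|\bar U)$. We write $k=-u_x$ and $w=u-\bar u$, and we use tildes for the other perturbations, as in $\tilde v=v-\bar v$.

Let $G(U,\xi)=a\eta$. Then

$$\partial_\xi G=a(L-Ks\eta),\qquad L=bw+\tilde v\,\bar p'-\tilde S\,\bar\theta'. \tag{8.2}$$

Let $p_1$ and $\theta_1$ be the linear Taylor terms of $\tilde p$ and $\tilde\theta$ in the variables $(v,S)$. Using (8.1) and the relation $\theta_v=-p_S$, we find

$$cL=cbw-bp_1-b\bar q\,\theta_1/\bar\theta. \tag{8.3}$$

The equations (1.2) give

$$\eta_t+\big((P-\bar P)w\big)_x=\xi_tL+\chi b(P-\bar P-cw)+\bar qk-\bar\theta S_t .$$

Therefore, on $I$,

$$\partial_tG+\big(a(P-\bar P)w\big)_x=(\xi_t-c)\,\partial_\xi G+a\mathcal F,$$

where

$$\mathcal F=-Ks\big(c\eta+\chi(P-\bar P)w\big)+cL+\chi b(P-\bar P-cw)+\bar qk-\bar\theta S_t .$$

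Integrate this identity across the layer and compare with (3.4). With $H=\int_I(G-G_+)\,dx$ and $\mathcal R=\int_Ia\mathcal F\,dx$, we obtain

$$J+\dot H=\mathcal R+\int_I(\xi_t-c)\,\partial_\xi G\,dx+a_+\theta_+\int_IS_t\,dx. \tag{8.4}$$

In the core, $\chi_t=0$ and $|L|\le Cs\sqrt\eta$. Outside the core, the identities $|k|^3=v\theta S_t$ and $\theta_t=(\gamma-1)(\theta S_t+\theta k/v)$, together with the decay of $\chi$, give

$$1+|w|+|\tilde v|+|\tilde S|+\sqrt{v\theta}\le C_r\eta,\quad \chi|P-\bar P|\le C_r(1+S_t^{2/3}),\quad |\chi_t|\le C_r(1+S_t). \tag{8.5}$$

For $K$ large, it follows that for every $|\xi|\le\ell$,

$$\partial_\xi G\le Cs\ \text{ in the core},\qquad \partial_\xi G\le-\tfrac14Ks\eta\le-s\ \text{ outside the core}. \tag{8.6}$$

Integrating in $\xi$ proves (7.2) for the shock.

### 8.3. The estimate at a fixed time

Split $I$ into $I_c$, where $(v,\theta)$ lies in the core, and its complement $I_e$. Set

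$$m=\int_I\eta,\qquad m_e=\int_{I_e}\eta,\qquad D_e=\int_{I_e}S_t,\qquad Y=-\frac1s\int_I\partial_\xi G .$$

Then $|I_c|\le2\ell\le|I|$ and $|I_e|\le C_rm_e$. By (8.2) and (8.5),

$$Y\ge\tfrac12Km-C\sqrt m-C_rm_e\ge\tfrac18Km-C/K. \tag{8.7}$$

Let $A=\omega^2/v_*$ and $M=3A$.

**Lemma 8.2.** *If $Y\le2/K$, then $|I|\le3\ell$ and*

$$\mathcal R-\tfrac12MsY^2\le-c_0(D_e+Ksm_e).$$

*Proof.* By (8.7), $m\le C/K^2$. This gives the bound on $|I|$.

*Step 1: pointwise estimates.* On $I_e$, we have $\bar q|k|\le Cs^2(v\theta S_t)^{1/3}$. Young's inequality and (8.5) then give

$$\mathcal F\le-c_0(Ks\eta+S_t)+C_rs(1+K|w|)^3. \tag{8.8}$$

On $I_c$, set $j=k-b=-w_x$ and $\Gamma=(|k|k-b^2)j$. Considering the cases $k\ge0$ and $k<0$ separately, one checks that

$$\Gamma\ge\tfrac45bj^2,\qquad \Gamma\ge\tfrac12|j|^3,\qquad \big||k|k-b^2\big|\le2b|j|+j^2. \tag{8.9}$$

By (8.3) and $\theta S_t=qk$, we have on $I_c$

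$$\mathcal F=-Ks(c\eta+\tilde pw)+b(\tilde p-p_1)+\mathcal F_v,$$

$$\mathcal F_v=-(q-\bar q)(j+Ksw)+\frac{\tilde\theta}\theta(qk-\bar qb)+b\bar q\Big(\frac{\tilde\theta}\theta-\frac{\theta_1}{\bar\theta}\Big).$$

Here

$$q-\bar q=\frac{|k|k-b^2}v+O(b^2|\tilde v|),\qquad |qk-\bar qb|\le C(b^2|j|+|j|^3+b^3|\tilde v|).$$

Also $|\tilde\theta|\le Cr$, and the last term of $\mathcal F_v$ is $O(b^3\eta)$. Young's inequality and (8.9) yield

$$\mathcal F_v\le-(1-\iota)\frac\Gamma{v_*}+C_Ks^3(\eta+|w|^3). \tag{8.10}$$

*Step 2: large dissipation.* Let $D_c=\int_{I_c}\Gamma$ and $D=D_c+D_e$. By Hölder's inequality,

$$\int_{I_c}|w_x|\le CD_c^{1/3},\qquad f_e:=\int_{I_e}|w_x|\le C_r\big(D_e^{1/3}m_e^{2/3}+sm_e\big). \tag{8.11}$$

Moreover $\min_I|w|\le C\sqrt m\le C/K$.

Suppose that $D\ge K^{-3}$. Then $1+\sup_I|w|^3\le C_KD$. By (8.8) and (8.10),

$$\mathcal R\le-c_0D+C_Ks\big(1+\sup_I|w|^3\big)\le-\tfrac12c_0D-Ksm_e$$

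for $s$ small. This proves the lemma in that case.

From now on we assume $D\le K^{-3}$. Then $f_e\le1/K$ and $|w|\le C/K$ on $I$. In particular, the last term of (8.8) is absorbed by the first.

*Step 3: expansion in the core.* Put $z=w+\tilde p/c$ and $\zeta^2=z^2+\tilde S^2$. The quantity $\zeta$ measures the distance from the direction of 1-waves.

In the variables $(p,S)$, the quadratic part of $\eta-w^2/2$ is diagonal. On $\{\tilde S=0\}$,

$$\eta-\tfrac12w^2=-\tfrac12v_p\tilde p^2-\tfrac13v_{pp}\tilde p^3+O(\tilde p^4).$$

For the ideal gas, at the state $\bar U$,

$$-v_p=c^{-2}+O(s),\qquad c^4v_{pp}=2A+O(\delta_1),\qquad p_{vv}/c^2=2A+O(\delta_1).$$

Substituting $\tilde p=c(z-w)$ gives

$$c\eta+\tilde pw\ge c_0\zeta^2+\tfrac23Aw^3-C(s+\delta_1|w|+w^2)w^2,$$

$$b(\tilde p-p_1)\le Abw^2+\iota sw^2+C_rs\zeta^2 .$$

Together with (8.10), these give on $I_c$

$$a\mathcal F\le-(1-\iota)\frac\Gamma{v_*}-c_0Ks\zeta^2+A\big(bw^2-\tfrac23Ksw^3\big)+\iota sw^2. \tag{8.12}$$

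We also have $\eta=w^2+O\big(|w|\zeta+\zeta^2+(s+|w|)w^2\big)$ and, by (8.3), $L=b(2w-z)+O(s\eta+s^3\sqrt\eta)$. Hence, on $I_c$,

$$-\partial_\xi G=Ksw^2-2bw+O\big(s\zeta+Ks\zeta^2+\iota s|w|\big). \tag{8.13}$$

*Step 4: reduction to a mean value.* Write $w=w_c+w_e$ on $I$, where $w_e(x)$ is the integral of $w_x\mathbf 1_{I_e}$ from $X$ to $x$. Then $|w_e|\le f_e$. We regard $w_c$ as a function of $\xi$. Its derivative is $-j$ on $\xi(I_c)$ and zero elsewhere. Define

$$\mu=\frac1s\int_{-\ell}^\ell bw_c\,d\xi,\qquad f=\sup_I|w-\mu|,$$

$$\Theta=\int_{I_c}\zeta^2+m_e,\qquad \mathcal G=D+Ks\Theta+s\mu^2 .$$

Each of $|\mu|$, $f$ and $\sqrt\Theta$ is at most $C/K$.

As in [13], we use the Legendre inequality

$$\int_{-1}^1(g-\bar g)^2dy\le\frac12\int_{-1}^1(1-y^2)g_y^2\,dy,$$

where $\bar g$ is the mean of $g$. With $y=\sin\omega\xi$ and (8.9), it gives

$$A\int b(w_c-\mu)^2d\xi\le\frac1{2v_*}\int_{I_c}bj^2\le\frac{5D_c}{8v_*}. \tag{8.14}$$

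The function $\xi\mapsto\int_0^\xi d\xi'/\cos\omega\xi'$ is integrable on $(-\ell,\ell)$. So the Cauchy–Schwarz inequality also gives $s\int(w_c-\mu)^2d\xi\le CD_c$. Combining this with (8.11), we have

$$C_rsf_e^2\le\iota\mathcal G,\qquad f^3+s\int_{I_c}w^2\le C\mathcal G,\qquad Ksf(\mu^2+f^2)\le\iota\mathcal G. \tag{8.15}$$

For the last bound, note that $Ks\mu^2f\le Ks^{1/4}\,s\mu^2$ if $f\le s^{1/4}$, and $Ks\mu^2f\le K\sqrt s\,f^3$ otherwise.

Now integrate (8.8) and (8.12). Use (8.14), (8.15) and $0\le2\ell-|I_c|\le C_rm_e$. The result is

$$\mathcal R\le-c_0(D+Ks\Theta)+As\mu^2\big(1-\tfrac43\ell K\mu\big)+\iota\mathcal G. \tag{8.16}$$

Similarly, integrate (8.13), and note that $I_e$ contributes $O(Km_e)=O(\sqrt\Theta)$ to $Y$. We get

$$Y=2\mu(\ell K\mu-1)+O\Big(\sqrt\Theta+\iota\|w\|_{L^2(I_c)}+Kf(|\mu|+f)+f_e\Big).$$

By (8.15), $s$ times the square of the error term is at most $\iota\mathcal G$. Therefore

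$$sY^2\ge2s\mu^2(\ell K\mu-1)^2-\iota\mathcal G .$$

Finally, $1-\frac43y-3(y-1)^2\le-\frac5{27}$ for every real $y$. Taking $y=\ell K\mu$ and recalling that $M=3A$, we conclude from (8.16) that

$$\mathcal R-\tfrac12MsY^2\le-c_0\mathcal G+\iota\mathcal G .$$

The lemma follows. ∎

### 8.4. The shift, and proof of Proposition 8.1

Define $X$ by $X(t_0)=x_0$ and

$$\chi(t,X)\,\dot X=-(c+\beta+\Xi),\qquad \beta=MY+\Lambda(Y-1/K)_+,\qquad \Xi=\int_I|\chi_t|\,dx .$$

Here $\chi(t,X)$ is the value of $\chi(v,\theta)$ at $(t,X)$. The large constant $\Lambda$ may depend on the solution.

For a fixed solution, $\chi$ is bounded below, and the right side is bounded and continuous in $(t,X)$. Peano's theorem provides $X$. By (8.7), $c+\beta\ge c/2$, so $X$ is strictly decreasing. On $I$,

$$\xi_t=c+\beta+\Xi+\int_X^x\chi_t\,dx',\qquad\text{so that}\qquad 0\le\xi_t-c-\beta\le2\Xi .$$

Using this sign and (8.6), we obtain

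$$\int_I(\xi_t-c)\,\partial_\xi G\le-s\beta Y+Cs\Xi. \tag{8.17}$$

To estimate the speed, let $d(t)=\int_I\frac{\ell-\xi}{2\ell}\,dx$. Then $\dot X+\dot d=-\frac1{2\ell}\int_I\xi_t\,dx$. Since $\chi\le1$, we also have $(\dot X+c)_+\le M|Y|$. It follows that

$$|\dot X+c|=-(\dot X+c)+2(\dot X+c)_+\le\dot d+C\big(|I_e|+(|\beta|+\Xi)|I|\big). \tag{8.18}$$

Put $\widetilde H=H-\tau sd$. By (8.4), (8.17) and (8.18),

$$J+\tau s|\dot X+c|+\frac{d\widetilde H}{dt}\le a_+\theta_+\int_IS_t+\mathcal R-s\beta Y+Cs\Xi+C\tau s\big(|I_e|+(|\beta|+\Xi)|I|\big). \tag{8.19}$$

We take $\tau_0=c_0/K$ with $c_0$ small, and distinguish two cases.

*If $Y\le2/K$,* then $I\subset(X,X+3\ell)$, and $\Xi+|I_e|\le C_r(D_e+m_e)$ by (8.5). Lemma 8.2 absorbs the terms containing $\Xi$ and $|I_e|$. The terms containing $\Lambda$ have a nonpositive sum, because $\tau\le\tau_0$. What remains, apart from the integral of $S_t$, is

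$$-\tfrac12MsY^2+C\tau s|Y|\le C\tau^2s .$$

*If $Y>2/K$,* then $|I|\le CKY$ by (8.7). The terms containing $\beta$ therefore add up to at most

$$-\tfrac12s\beta Y\le-s\Lambda/K^2 .$$

All other terms on the right of (8.19) are bounded by a constant that depends on the solution but not on $\Lambda$. We choose $\Lambda$ so large that the right side is negative.

In both cases, the left side of (8.19) is at most

$$a_+\theta_+\int_X^{X+3\ell}S_t\,dx+C\tau^2s .$$

It remains to bound the endpoint terms. By (8.6) and $|I_c|\le2\ell$,

$$\widetilde H=\int_I\int_{\xi(t,x)}^\ell\Big(-\partial_\xi G(U,\xi')-\frac{\tau s}{2\ell}\Big)\,d\xi'\,dx\ge-Cs .$$

On the other hand, $\widetilde H\le C_Ks\int_I(1+\eta(U|U_*))\,dx$.

We now return to the original scale. At time $t_0$, we have $\eta(U|U_*)\le2B$ on at least half of $(x_0,x_0+\sqrt\varepsilon)$. On that set $\chi$ is bounded below in terms of $B$. For $\varepsilon$ small, the integral of $\chi$ over the interval thus exceeds $2\ell\varepsilon$, and the interval contains $I(t_0)$. Hence

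$$\widetilde H(t_0)\le C_K(1+B)\sqrt\varepsilon,\qquad \widetilde H(t_1)\ge-Cs\varepsilon .$$

Integration in time proves the proposition. ∎

The parameters $r$, $K$ and $\delta_1$ are now fixed in terms of $\gamma$ and $U_*$. We choose $\delta_0$ so that Lemma 6.1 holds and all states of $\psi$ lie within $\delta_1$ of $U_*$.

## 9. Proof of Theorem 4.1

Fix $\delta$, $N$ and $\psi_0$, and let $n$ be given by Lemma 6.1. Fix also a small $\rho>0$. Write $U=U^\varepsilon$ and

$$F(t)=\int a\,\eta(U|\psi)\,dx .$$

### 9.1. The motion of the fronts

Fronts of type 2 never move. Starting at $t_0=0$, we repeat the following three operations.

*Resolution.* As long as two adjacent approaching fronts are within distance $4\rho$, bring them together and let them interact. To bring them together, move the right one to the left if it has type 1. Otherwise the left one has type 3, and we move it to the right. This operation takes no time, and it terminates by Lemma 6.1.

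*Displacement.* Move all 1-fronts to the left and all 3-fronts to the right by a common distance $y\in[\rho/2,\rho]$. This preserves the order.

By (3.2) and averaging in $y$, we can choose $y$ so that two conditions hold with $B=Cn\mathcal E/\rho$:

- every shock satisfies the hypothesis of Proposition 8.1, or its mirror image;
- along the line of slope $\lambda$ issuing from every rarefaction, $\int_{t_0}^TS_t\,dt\le B$.

*Evolution.* Move the rarefactions along these lines, and the shocks along the paths of Proposition 8.1. Stop at time $T$, or earlier when two adjacent approaching fronts reach distance $\rho$.

Adjacent fronts that do not approach never get closer, so the order is preserved. Every evolution that stops before $T$ is followed by an interaction. Hence there are at most $n+1$ cycles.

### 9.2. The weighted relative entropy

At an interaction, $\psi$ is unchanged as a function of $x$ and $a$ does not increase. So $F$ does not increase. There are at most $2n+1$ instantaneous moves. By (7.2) and (3.2), each raises $F$ by at most $C_{\mathcal E}\sqrt\rho$.

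During an evolution we use (3.4). The right neighbor of a 1-shock either approaches it, or has been separated from it by the displacement. In both cases it stays at distance at least $\rho/2$. The same holds for the left neighbor of a 3-shock.

For $\varepsilon$ small, the strips of width $3\ell\varepsilon$ in Proposition 8.1 are therefore disjoint, and each lies in a region where $a$ and $\psi$ are constant. The dissipation in (3.4) pays for all of them.

By Lemma 7.1, the rarefactions contribute at most $C\delta T+Cn\delta^{-3/2}B\varepsilon$ in total. Contacts contribute nothing.

A pseudo-shock at $x_0$ with velocity state $\bar u$ has

$$J=-a\,\Delta p\,\big(u(t,x_0)-\bar u\big).$$

To integrate this in time, let $Z(t,x)=\int_0^t(u-u_*)\,dt'$. Then $Z_x=v(t,x)-v(0,x)$. By (3.2), both the mean and the oscillation of $Z(t,\cdot)$ on unit intervals are bounded. Hence $|Z|\le C_{\mathcal E,T}$ everywhere.

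By parts (2) and (3) of Lemma 6.1, the variations in time of $a\Delta p$, summed over all pseudo-shocks, are at most $C2^{-N}$. Summation by parts then shows that the pseudo-shocks contribute at most $C_{\mathcal E,T}2^{-N}$.

Let

$$\Sigma(t)=\int_0^t\sum_{\rm shocks}|\sigma|\,|\dot X-\lambda|\,dt',$$

where $\lambda$ is now the Rankine–Hugoniot speed of the shock. Collecting the estimates above, we have

$$F(t)+\tau\Sigma(t)\le F(0)+C(\tau^2+\delta)T+C_{\mathcal E,T}\big(2^{-N}+n\sqrt\rho\big)+o(1) \tag{9.1}$$

as $\varepsilon\to0$, uniformly for $t\le T$. By (3.3), $F(0)\le C(F_0+\delta)+o(1)$.

### 9.3. Comparison with the semigroup

Apply (2.1) on each evolution interval. The integrand is a sum of contributions from the fronts:

- a shock contributes at most $C|\sigma||\dot X-\lambda|$;
- a rarefaction contributes at most $C\sigma^2$;
- a group of type 2 fronts at one point contributes at most $C|\Delta p|$, where $\Delta p$ is their total pressure jump.

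Each instantaneous move changes $\psi$ by at most $C\rho$ in $L^1$. Therefore

$$\|\psi(t)-\mathcal S_tU^0\|_{L^1}\le C\big(\Sigma(t)+\delta+(\delta+2^{-N})T+n\rho\big). \tag{9.2}$$

Combine (9.1) and (9.2), and recall that $a\ge1$. Given $\alpha$, choose first $\delta$ small and $N$ large, which fixes $n$. Then choose $\rho$ small, and finally $\varepsilon$ small. This proves Theorem 4.1. ∎

## 10. Global existence

We prove Theorem 2.1. By scaling, take $\varepsilon=1$. Consider the staggered scheme

$$\dot v_j=d_j,\qquad \dot\theta_j=-(\gamma-1)P_jd_j,\qquad \dot u_{j+1/2}=-\frac{P_{j+1}-P_j}h,$$

$$d_j=\frac{u_{j+1/2}-u_{j-1/2}}h,\qquad v_jP_j=\theta_j-|d_j|d_j .$$

The initial values are cell averages of $v_0,\theta_0$ and nodal values of $u_0$. Since $\partial_xu_0\le\sqrt{\theta_0}$, Jensen's inequality gives $P_j(0)\ge0$.

This is a locally Lipschitz ODE in $U_*+\ell^2$. It satisfies $\dot S_j=|d_j|^3/(v_j\theta_j)$ and the discrete version of (3.2). For fixed $h$, the states therefore remain in a compact set, and the solution is global.

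In the rest of the section, constants may depend on the data and on $T$, but not on $h$.

*Step 1: positivity.* Let $\Delta_h$ be the discrete Laplacian. Since $\dot d_j=-\Delta_hP_j$, we have

$$\dot P_j=\frac{|d_j|}{v_j}\big(2\Delta_hP_j-\gamma\,\mathrm{sgn}(d_j)P_j\big). \tag{10.1}$$

This is the analogue of the effective viscous flux equation used by Li [15] for a linear viscosity. The minimum principle gives $P_j\ge0$, that is, $d_j\le\sqrt{\theta_j}$.

By the energy bound, the increasing variation of $u$ on unit intervals is bounded. Together with the $\ell^2$ bound, this bounds $u$ pointwise, and then bounds $h\sum|d_j|$ on unit intervals.

Let $r_0=\gamma^{-1/2}$. By Chebyshev's inequality, at each time every interval of length $r_0/8$ contains a cell where $|d_j|$, $\theta_j$ and $1/v_j$ are bounded. In that cell $P_j\le M_0$, for some constant $M_0$.

*Step 2: a modulus of continuity for $P$.* We use a two-point maximum principle, in the spirit of [14]. Let

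$$\Omega(x)=M_1\big(2x/r_0-x^2/r_0^2\big)\ \text{ for }0\le x\le r_0,\qquad \Omega(x)=M_1\ \text{ for }x\ge r_0,$$

and set

$$W(t)=\sup_{i,j}\big(P_i-P_j-\Omega(|i-j|h)\big)\ge0 .$$

Choose $M_1\ge4M_0$ so large that $W(0)=0$.

Suppose that $0<W<M_1/8$. By Step 1,

$$\sup_jP_j\le M_0+\Omega(r_0/8)+W\le\tfrac58M_1 .$$

Since $P_j\ge0$ and $P_j\to p_*$ as $|j|\to\infty$, the supremum defining $W$ is attained, and only at pairs with $0<|i-j|h<r_0/2$. At such a pair,

$$\Delta_hP_i\le-2\gamma M_1,\qquad \Delta_hP_j\ge2\gamma M_1 .$$

By (10.1), $\dot P_i\le0\le\dot P_j$. So $W$ cannot increase in this range, and $W\equiv0$. We conclude that

$$0\le P_j\le M_1,\qquad |P_{j+1}-P_j|\le Ch .$$

*Step 3: bounds on the state.* The entropy $S_j$ is nondecreasing. When $\dot v_j<0$, we have $e^{(\gamma-1)S_j}v_j^{-\gamma}\le P_j\le M_1$. Hence $v_j$ is bounded below.

The inequality $|d_j|\le\sqrt{\theta_j}+\sqrt{M_1v_j}$ and Gronwall's lemma bound $v_j$, $\theta_j$ and $d_j$ from above. The lower bound on $S_j$ then bounds $\theta_j$ from below.

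*Step 4: compactness.* Write $|d|d=z$, where $z=\theta(v,S)-vP$. On the compact set of states just found, $\partial_vz\le-c_0$.

Let $[\,\cdot\,]$ denote the difference between two neighboring cells. If $|[v]|>C(|[S]|+|[P]|)$, then $[d]=\frac d{dt}[v]$ has the sign opposite to $[v]$. Therefore

$$|[v](t)|\le|[v](0)|+C\sup_{t'\le t}\big(|[S]|+|[P]|\big)(t').$$

Since $\dot S=|z|^{3/2}/(v\theta)$ is a Lipschitz function of $(v,S,P)$, Gronwall's lemma gives $|[v]|+|[S]|\le Ch$.

Thus the interpolants of $v$, $u$ and $\theta$ are uniformly Lipschitz in $(t,x)$, and $d$ is uniformly $\frac12$-Hölder in $x$. Because $d$ is the difference quotient of $u$, which is Lipschitz in time, $d$ is also equicontinuous in time.

By the Arzelà–Ascoli theorem, a subsequence converges locally uniformly as $h\to0$, together with $d$ and $P$. The limit solves (1.2), inherits all the bounds above, and satisfies $U-U_*\in L^\infty_tL^2_x$ by Fatou's lemma. This proves Theorem 2.1. ∎
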